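\documentclass[aps,pra,twocolumn,nofootinbib]{revtex4}

\usepackage{amsmath,amssymb}

\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\braket}[2]{\langle #1|#2\rangle}
\newcommand{\moy}[1]{\langle #1\rangle}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Ex}{\mathbb{E}}

\begin{document}

\title{The Noise Thresholds of One-Way Quantum Key Distribution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The error rate that quantum key distribution (QKD) can tolerate with one-way classical post-processing has been known only within bounds. For BB84, it lies between about $13\%$ and $14.64\%$. We determine it exactly. BB84 yields a key against the most general attacks if and only if the error rate is below $(1-1/\sqrt2)/2\approx14.64\%$. The threshold of the six-state protocol is the root of a cubic equation, $16.24\%$, where $14.59\%$ had been achieved. The coherent-state protocol with reverse reconciliation tolerates as much noise under collective attacks as under individual ones.

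All these results come from one criterion: a key can be extracted whenever the receiver estimates some function of the sender's symbol with a smaller mean-square error than any measurement of the eavesdropper can reach. The proof shows that the key rate is positive. It does not provide rates of practical size.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{One-way key distribution}

A QKD protocol leaves Alice and Bob with two correlated lists of symbols, and the eavesdropper Eve with a quantum system. The lists are turned into a secret key by public discussion. In the standard setting, called \textit{one-way}, only one of the partners speaks.

The review by Scarani \textit{et al.}~\cite{review} collects the one-way security bounds for the main platforms. For BB84 with single photons and error rate $Q$, the number of secret bits per raw bit, or \textit{secret fraction}, satisfies
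\begin{equation}
r\geq1-2h(Q),
\end{equation}
where $h$ is the binary entropy. This bound vanishes at $Q\approx11\%$. The review reports that the critical value rises to $12.9\%$ if Alice randomizes her data beforehand. A known attack forbids any one-way key from $14.64\%$ on. The position of the true threshold within this interval has remained open.

\subsection{Scope of this paper}

\subsubsection{Focus}

We show that the threshold is the upper end of the interval. More generally, if $\varepsilon_z$ and $\varepsilon_x$ are the error rates in the two bases, BB84 has $r>0$ against general attacks \textit{if and only if}
\begin{equation}
(1-2\varepsilon_z)^2+(1-2\varepsilon_x)^2>1.
\label{main}
\end{equation}
We also obtain the exact condition for the six-state protocol and for the coherent-state protocol with reverse reconciliation, and a wider security region for decoy states. The quantum part of each protocol is unchanged. The gain comes from a new classical pre-processing.

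\subsubsection{Outline}

Section \ref{secelem} recalls earlier work and the theorems that we use. Section \ref{secfrac} establishes the general criterion. It is applied to discrete variables in Sec.~\ref{secdv} and to continuous variables in Sec.~\ref{seccv}. Section \ref{seccomp} compares the old and new thresholds, and Sec.~\ref{secpersp} discusses what remains open. Three technical proofs are given in the Appendices.

\section{The Elements of the Problem}
\label{secelem}

\subsection{Milestones}

\subsubsection{The gap opens: 1997--2008}

Fuchs \textit{et al.}~\cite{fuchs} found the optimal individual attack on BB84. It makes Eve as well informed as Bob at $Q\approx14.64\%$. Security against general attacks was proved up to $11\%$ by Shor and Preskill \cite{sp}. The same method gives $12.6\%$ for the six-state protocol \cite{lo}.

Kraus, Gisin and Renner \cite{kgr} reached $12.4\%$ and $14.1\%$ by letting Alice flip her bits at random. For the six-state protocol they also reported a numerical upper bound of $16.23\%$, while an argument of symmetric extension gives $1/6$ \cite{moroder}. Combining the added noise with repetition codes brought BB84 to $12.92\%$ \cite{srs} and the six-state protocol to $14.59\%$ \cite{kern}. Kern and Renes observed that, for BB84, this method appears to saturate around $13\%$. To our knowledge, no better method has been found since.

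\subsubsection{Neighboring problems: 2026}

The corresponding question for \textit{two-way} post-processing has just been settled: Chau's values of $20\%$ and $27.6\%$ \cite{chau} are optimal \cite{sun,mishra,shi}. In that case the known protocol was the best one and the upper bound had to move. In the one-way case we find the opposite.

Two other lines of work are close to ours. First, the quantum capacity of qubit channels has been studied through the Gaussian channels that emerge from many uses \cite{choir,gaussland}. In particular, Ref.~\cite{gaussland} shows that the channel with independent bit and phase flips has positive quantum capacity until it becomes antidegradable, which happens at the same value of $14.64\%$. That result is about quantum codes, with joint quantum operations at both ends. It does not provide a key from BB84 data, for which the signals are prepared and measured one by one in fixed bases.

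Second, Zhu and Wang \cite{zhu} and Hirche \cite{hirche} have proved that privacy is impossible under suitable conditions stating that the environment estimates as well as the receiver. Our criterion goes in the other direction: it turns an advantage in estimation into a key.

\subsection{Generic protocol}

After sifting, each signal gives Alice a symbol $A$ and Bob a symbol $B$, both from finite alphabets. Their joint distribution $P(a,b)$ is known from parameter estimation. In a \textit{collective attack}, Eve acts identically and independently on each signal. She is left with a system $E$, whose state is $\rho_a$ when $A=a$. All earlier announcements are included in $E$.

In the post-processing, Alice may use private randomness and send any public message, while Bob sends none. For reverse reconciliation the roles are exchanged. We write $r$ for the largest secret fraction that such procedures achieve in the limit of long keys, with the usual trace-distance definition of security \cite{review}.

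\subsection{Notions of security}
\label{sstools}

We rely on three known results. For the first two, suppose that Alice applies a random map to each block of $n$ symbols. She keeps one output $U$ and announces another, $V$.

\begin{itemize}
\item[(S1)] \textit{Collective attacks} \cite{dw,renner}. Error correction and privacy amplification on the values of $U$ achieve
\begin{equation}
r\geq\frac1n\inf\left[H(U|E^nV)-H(U|B^nV)\right].
\label{dw}
\end{equation}
The infimum runs over the attacks compatible with the observed statistics. For infinite-dimensional $E$, see \cite{furrer}.

\item[(S2)] \textit{General attacks} (\cite{renner}, Sec.~6.5). If Alice's and Bob's systems are finite-dimensional and the signals are randomly permuted, the bound (\ref{dw}) holds for any fixed $n$ against general attacks. The infimum then runs over the compatible single-signal states $\rho_{AB}$, with $E$ a purifying system.

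\item[(S3)] \textit{Classical eavesdropper} \cite{ac}. If Eve measures each system and obtains a classical variable $Z$, the optimal one-way secret fraction is
\begin{equation}
\max\left[I(U:B|V)-I(U:Z|V)\right].
\label{ac}
\end{equation}
The maximum runs over the Markov chains $V-U-A-(B,Z)$.
\end{itemize}

\section{Secret Fraction}
\label{secfrac}

\subsection{Estimation errors}

Let $d(a)$ be a real function of Alice's symbol. The smallest mean-square errors with which Bob and Eve can estimate it are
\begin{align}
m_B&=\min_g\,\Ex\left[(d(A)-g(B))^2\right],\\
m_E&=\inf_T\,\sum_aP(a)\,\Tr\left[\rho_a\,(T-d(a))^2\right],
\label{me}
\end{align}
where $T$ is a bounded observable on $E$ \cite{personick}. Generalized measurements do no better. Indeed, a measurement $\{\Pi_z\}$ with estimates $z$ can be replaced by $T=\sum_zz\Pi_z$, which satisfies $T^2\leq\sum_zz^2\Pi_z$. In particular, no operation on $E$ can decrease $m_E$.

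\subsection{A sufficient condition for a key}

The quantity $m_E$ involves measurements on a single system, so it belongs to the analysis of individual attacks. It nevertheless controls collective ones.

\medskip
\noindent\textbf{Theorem 1.} \textit{Fix $P(a,b)$, a function $d$ and a number $m>m_B$. There exist a block length $n$, a pre-processing $A^n\to(U,V)$ and a number $r_0>0$, depending only on these data, such that}
\begin{equation}
H(U|E^nV)-H(U|B^nV)\geq n\,r_0
\end{equation}
\textit{for every collective attack with $m_E\geq m$.}
\medskip

The idea is the following. Alice codes one bit in the sign of a small bias of her block, and she draws the size of the bias at random. Bob is rarely wrong when the bias is large. Eve's state is a mixture over the sizes, and a mixture of pure states dominates a multiple of each of their superpositions. We choose the sizes so that one such superposition is close to the \textit{unbiased} state, which says nothing about the sign.

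\subsection{Proof of the condition}

In this subsection entropies are in natural units. By shifting and rescaling $d$, we may assume $\Ex\,d=0$ and $|d|\leq1$. Let $g(b)=\Ex[d(A)|B=b]$ and
\begin{gather}
F_B=\Ex\,d^2-m_B=\Ex\,g^2,\nonumber\\
F_E=\Ex\,d^2-m_E,\qquad f=\Ex\,d^2-m.
\end{gather}
Every attack has $m_E\leq\Ex\,d^2$, so there is nothing to prove if $f<0$. Lowering $m$ slightly if needed, we have $f>0$. The hypotheses then read
\begin{equation}
F_E\leq f,\qquad \kappa\equiv F_B/f>1.
\end{equation}

\subsubsection{Biased blocks}

For $|\theta|\leq\frac12$ let $P_\theta(a)=P(a)[1+\theta d(a)]$. A block \textit{of amplitude} $\xi$ consists of $n$ independent symbols drawn from $P_\theta$, with
\begin{equation}
\theta=\frac{2\xi}{\sqrt{fn}}.
\label{theta}
\end{equation}
We shall use finitely many amplitudes, fixed before $n$ is chosen. Thus $|\theta|\leq\frac12$ for large $n$.

Bob computes the statistic
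\begin{equation}
S=\frac{\sqrt f}{2F_B\sqrt n}\sum_{i=1}^ng(B_i).
\end{equation}
Under $P_\theta$, the bounded variable $g(B)$ has mean $\theta F_B$ and variance $F_B+O(\theta)$. By the central limit theorem, $S$ tends in distribution to a Gaussian variable of mean $\xi$ and variance
\begin{equation}
\sigma^2=\frac1{4\kappa}.
\end{equation}
Its second moment converges too.

Eve's state is $\omega_\xi=[\sum_aP_\theta(a)\rho_a]^{\otimes n}$. The following fact is proved in Appendix \ref{apppur}.

\medskip
\noindent\textbf{Lemma 1.} \textit{Let $E$ be finite-dimensional and $F_E\leq f$. The states $\omega_\xi$ with $|\xi|\leq\xi_{\max}$ have purifications $\Psi_\xi$ such that}
\begin{equation}
\braket{\Psi_\xi}{\Psi_{\xi'}}=e^{-(\xi-\xi')^2/2}+O(n^{-1/2}).
\label{gram}
\end{equation}
\textit{The error bound depends only on $f$ and $\xi_{\max}$.}
\medskip

The limiting scalar products are those of the wave packets
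\begin{equation}
\psi_\xi(q)=(2/\pi)^{1/4}\,e^{-(q-\xi)^2}.
\end{equation}
These have variance $1/4$ in position, which is larger than Bob's variance $\sigma^2$. The next fact, proved in Appendix \ref{appgauss}, allows us to exploit any such difference.

\medskip
\noindent\textbf{Lemma 2.} \textit{For every $\gamma>1$ and $s>0$, there are finitely many $\xi_j\geq0$ and real $c_j\neq0$ such that}
\begin{equation}
\Big\|\psi_0-\sum_jc_j\psi_{\xi_j}\Big\|<\frac15,\qquad
\sum_j|c_j|\,e^{-\gamma\xi_j^2}\leq s.
\label{approx}
\end{equation}

\subsubsection{The pre-processing}

Choose $\gamma$ with $1<\gamma<\kappa$, and set
\begin{equation}
\Lambda=\frac{2\gamma\kappa}{\kappa-\gamma},\quad
C=2+\Lambda\sigma^2,\quad s=\frac1{\sqrt{8C}}.
\label{consts}
\end{equation}
Take $\xi_j$ and $c_j$ from Lemma 2, and define the probabilities
\begin{equation}
p_j=\frac{|c_j|\,e^{\gamma\xi_j^2}}{\cal N},\qquad
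{\cal N}=\sum_j|c_j|\,e^{\gamma\xi_j^2}.
\end{equation}
For $u=\pm1$, let $R_u$ be the distribution of a block whose amplitude is $u\xi_j$ with probability $p_j$.

Alice's actual block is distributed according to $P^{\otimes n}$, and she obtains $R_\pm$ by rejection. On the string $a^n$, she announces ``accept'' and sets $U=u$ with probability
\begin{equation}
\frac12\left(\frac23\right)^n\frac{R_u(a^n)}{P^{\otimes n}(a^n)}.
\end{equation}
The two probabilities add up to at most 1, because $P_\theta\leq\frac32P$. Otherwise she announces ``reject'' and sets $U=1$.

A block is accepted with probability $(2/3)^n$. Conditioned on acceptance, $U$ is uniform and $A^n$ has distribution $R_U$. Rejected blocks contribute to neither entropy in (\ref{dw}). The next two estimates are conditioned on acceptance.

\subsubsection{Bob's uncertainty}

Let Bob assign the probability $(1+e^{-u\Lambda S|S|})^{-1}$ to the value $u$. A conditional entropy is at most the expected logarithmic loss of any such assignment. Therefore
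\begin{equation}
H(U|B^n)\leq\Ex\,\ell(US),\quad
\ell(y)=\ln\big(1+e^{-\Lambda y|y|}\big).
\end{equation}
The function $\ell$ is continuous and $0\leq\ell(y)\leq1+\Lambda y^2$. Since $S$ converges in distribution and in second moment, the right-hand side tends to $\sum_jp_j\Ex\,\ell(G_j)$. Here $G_j$ is Gaussian with mean $\xi_j$ and variance $\sigma^2$.

For $y\geq0$ we have $\ell(y)\leq e^{-\Lambda y^2}$. The contribution of this region is at most
\begin{equation}
\Ex\,e^{-\Lambda G_j^2}\leq
\exp\left(-\frac{\Lambda\xi_j^2}{1+2\Lambda\sigma^2}\right)
=e^{-2\gamma\xi_j^2}.
\end{equation}
For $y<0$ we have $(y-\xi_j)^2\geq y^2+\xi_j^2$. The density of $G_j$ is then at most $e^{-2\kappa\xi_j^2}$ times the centered one, and this region contributes at most $\frac12(1+\Lambda\sigma^2)e^{-2\kappa\xi_j^2}$.

The sum of the two contributions is strictly less than $Ce^{-2\gamma\xi_j^2}$. Hence, for all large $n$,
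\begin{equation}
H(U|B^n)\leq C\sum_jp_je^{-2\gamma\xi_j^2}\leq\frac{Cs}{\cal N}.
\label{hbob}
\end{equation}

\subsubsection{Eve's uncertainty}

Suppose first that $E$ is finite-dimensional. We give Eve the purifications of Lemma 1, which can only help her. Her state for $U=u$ becomes
\begin{equation}
\Omega_u=\sum_jp_j\ket{\Psi_{u\xi_j}}\bra{\Psi_{u\xi_j}}.
\end{equation}
Let $\ket{v_u}=\sum_jc_j\ket{\Psi_{u\xi_j}}$. For any vector $\chi$, the Cauchy--Schwarz inequality gives
\begin{equation}
|\braket{\chi}{v_u}|^2\leq\Big(\sum_j\frac{c_j^2}{p_j}\Big)\bra{\chi}\Omega_u\ket{\chi}.
\end{equation}
The sum in parentheses is at most ${\cal N}s$, so
\begin{equation}
\Omega_u\geq\frac{\ket{v_u}\bra{v_u}}{{\cal N}s}.
\label{dom}
\end{equation}
The norm $\|v_u-\Psi_0\|$ depends only on scalar products, and the limit in (\ref{gram}) is invariant under reversing all the amplitudes. By (\ref{approx}), $\|v_\pm-\Psi_0\|\leq\frac15$ once $n$ exceeds a value that does not depend on the attack.

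Let Eve guess $U$ with any measurement $\{\Pi_+,\Pi_-\}$. By (\ref{dom}), her error probability satisfies
\begin{equation}
p_{\rm err}\geq\frac{\|\sqrt{\Pi_-}\,v_+\|^2+\|\sqrt{\Pi_+}\,v_-\|^2}{2{\cal N}s}.
\end{equation}
The numerator is the squared norm of $\sqrt{\Pi_-}v_+\oplus\sqrt{\Pi_+}v_-$. This vector lies within $\sqrt2/5$ of the unit vector $\sqrt{\Pi_-}\Psi_0\oplus\sqrt{\Pi_+}\Psi_0$. The numerator is therefore at least $(1-\sqrt2/5)^2>\frac12$.

The conditional entropy is at least the min-entropy, which equals $-\ln(1-p_{\rm err})$ for the best measurement \cite{krs}. We conclude that
\begin{equation}
H(U|E^n)\geq\frac1{4{\cal N}s}.
\label{heve}
\end{equation}

If $E$ is infinite-dimensional, project it on its first $k$ basis vectors and output a flag when the projection fails. This operation does not decrease $m_E$, so (\ref{heve}) holds for every $k$ with the same $n$. As $k\to\infty$, the states converge in trace norm. The conditional entropy of a bit is continuous in that norm, whatever the dimension of the conditioning system \cite{winter}. Thus (\ref{heve}) holds in general.

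Finally, (\ref{consts}) gives $Cs=1/(8s)$. Subtracting (\ref{hbob}) from (\ref{heve}) and including the probability of acceptance proves Theorem 1, with
\begin{equation}
r_0=\frac{(2/3)^n}{8n{\cal N}s}.
\label{r0}
\end{equation}

\subsection{An exact condition when Bob holds a bit}

When Bob's symbol is binary, Theorem 1 leads to a complete answer in terms of a single signal.

\medskip
\noindent\textbf{Theorem 2.} \textit{Let $B=\pm1$, and fix a collective attack with finite-dimensional $E$. The one-way secret fraction against this attack vanishes if and only if there is an observable $T$ such that}
\begin{equation}
\Tr(\rho_aT)=\Ex[B|A=a],\qquad\Tr(\rho_aT^2)\leq1
\label{mimic}
\end{equation}
\textit{for all $a$ with $P(a)>0$. In that case, it is enough for Eve to measure $T$ on each system.}
\medskip

The proof is in Appendix \ref{appbin}. Condition (\ref{mimic}) is a simple instance of the variance-dominating observables of \cite{zhu}. The new part of the theorem is its necessity.

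\section{Discrete-variable protocols}
\label{secdv}

\subsection{Generic assumptions and tools}

We use the entanglement-based description. Alice and Bob each hold a qubit, and the global state $\Psi_{ABE}$ is pure. With the conventions of \cite{review}, we write $t_k=1-2\varepsilon_k$, so that
\begin{gather}
t_x=\moy{\sigma_x\otimes\sigma_x},\qquad t_y=-\moy{\sigma_y\otimes\sigma_y},\nonumber\\
t_z=\moy{\sigma_z\otimes\sigma_z}.
\end{gather}
The error rates in the measured bases are the only parameters used. The raw symbols $A,B=\pm1$ are the outcomes of $\sigma_z$, and we take $d(a)=a$.

For each signal, Alice announces a random sign by which both partners multiply their symbols. This leaves $m_E$ unchanged. It makes $P(a,b)=(1+t_zab)/4$ for every attack, whence
\begin{equation}
m_B=1-t_z^2.
\label{mbdv}
\end{equation}

Eve's error with the observable $T$ is $\|(\sigma_z^A-T)\Psi\|^2$. Any observable $M$ of Alice and Bob commutes with $T$. The uncertainty relation then gives
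\begin{equation}
m_E\,\moy{M^2}\geq\tfrac14\left|\moy{[\sigma_z^A,M]}\right|^2.
\label{rob}
\end{equation}

\subsection{BB84 coding: lower bounds}

\subsubsection{Single photons}

Choosing $M=\sigma_y\otimes\sigma_x$ in (\ref{rob}) gives
\begin{equation}
m_E\geq t_x^2
\label{mebb}
\end{equation}
for every state compatible with $\varepsilon_x$. If (\ref{main}) holds, Theorem 1 applies with $m=t_x^2$. One pre-processing then makes the infimum in (\ref{dw}) positive. By (S2), $r>0$ against general attacks.\footnote{For fixed $n$, the entropies in (\ref{dw}) are continuous functions of $\rho_{AB}$. A small tolerance in the parameter estimation therefore preserves positivity.}

For $\varepsilon_x=\varepsilon_z=Q\leq\frac12$, the condition reads
\begin{equation}
Q<\frac12\left(1-\frac1{\sqrt2}\right)\approx14.64\%.
\end{equation}

\subsubsection{Laser pulses and decoy states}

Consider collective attacks in the model of Ref.~\cite{review}, Sec.~IV, with tagged multi-photon pulses and squashed detectors \cite{gllp}. A fraction $Y_0$ of the raw key comes from empty pulses. A fraction $Y_1$ comes from single photons, whose error rate in the conjugate basis is $\varepsilon_1$. The total error rate is $Q$.

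We give Eve the photon number, so that $m_E$ is the average of her errors on the different classes of pulses. Her error is 1 on empty pulses and obeys (\ref{mebb}) on single photons. On the other pulses we bound it by zero. Theorem 1 yields a key whenever
\begin{equation}
Y_0+Y_1\left[1-4\varepsilon_1(1-\varepsilon_1)\right]>4Q(1-Q).
\label{decoy}
\end{equation}
With ideal error correction, the formula of \cite{review} requires
\begin{equation}
Y_0+Y_1\left[1-h(\varepsilon_1)\right]>h(Q).
\end{equation}
Each binary entropy $h(p)$ has thus been replaced by $4p(1-p)$, which is strictly smaller for $0<p<\frac12$.

\subsection{Six-state coding: lower bound}

Now $t_y$ is also known, and we take
\begin{equation}
M=(\alpha+\beta)\,\sigma_y\otimes\sigma_x+(\alpha-\beta)\,\sigma_x\otimes\sigma_y.
\end{equation}
One finds $\moy{M^2}=2\alpha^2(1+t_z)+2\beta^2(1-t_z)$. The right-hand side of (\ref{rob}) is $[\alpha(t_x+t_y)+\beta(t_x-t_y)]^2$. Optimizing over real $\alpha$ and $\beta$ gives
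\begin{equation}
m_E\geq m_6\equiv\frac{(t_x+t_y)^2}{2(1+t_z)}+\frac{(t_x-t_y)^2}{2(1-t_z)}.
\label{m6}
\end{equation}
Here and below, terms with a vanishing denominator are omitted. By Theorem 1 and (S2), $r>0$ against general attacks if
\begin{equation}
m_6>1-t_z^2.
\label{six}
\end{equation}
The same holds with $x$ or $y$ as the key basis, after permuting the indices.

For equal error rates $Q\leq\frac12$, set $t=1-2Q$. Condition (\ref{six}) becomes $t^3+3t^2-t-1>0$. The only positive root of this cubic is $t_*\approx0.67513$, so the condition is
\begin{equation}
Q<\frac{1-t_*}2\approx16.24\%.
\end{equation}

\subsection{Matching upper bounds}

Let Eve distribute the Bell-diagonal state with the given $t_x,t_y,t_z$. Call $\lambda_1,\dots,\lambda_4$ its weights on $\Phi^+,\Phi^-,\Psi^+,\Psi^-$, and $e_1,\dots,e_4$ the corresponding basis of her purification. Given $A=a$, her state is the sum of the projectors on the unnormalized vectors
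\begin{equation}
\sqrt{\lambda_1}\,e_1+a\sqrt{\lambda_2}\,e_2,\qquad
\sqrt{\lambda_3}\,e_3+a\sqrt{\lambda_4}\,e_4.
\end{equation}
Consider the observable
\begin{equation}
T_0=\frac{2\sqrt{\lambda_1\lambda_2}}{\lambda_1+\lambda_2}\ket{e_1}\bra{e_2}
+\frac{2\sqrt{\lambda_3\lambda_4}}{\lambda_3+\lambda_4}\ket{e_3}\bra{e_4}+\mbox{h.c.}
\end{equation}
It satisfies $\Tr(\rho_aT_0)=aF$ and $\Tr(\rho_aT_0^2)=F$, where
\begin{equation}
F=\frac{4\lambda_1\lambda_2}{\lambda_1+\lambda_2}+\frac{4\lambda_3\lambda_4}{\lambda_3+\lambda_4}=1-m_6.
\end{equation}
The last equality follows from $t_x+t_y=2(\lambda_1-\lambda_2)$, $t_x-t_y=2(\lambda_3-\lambda_4)$ and $1+t_z=2(\lambda_1+\lambda_2)$.

If (\ref{six}) fails, then $t_z^2\leq F$, and $T=t_zT_0/F$ satisfies (\ref{mimic}). If $t_z=0$, or if Alice and Bob have used different bases, $T=0$ does. Suppose that (\ref{six}) fails for every key basis. Eve then measures the appropriate $T$ once the bases are announced. By Appendix \ref{appbin}, no key can be extracted, even from the data of all the bases together. The state is symmetric between Alice and Bob, so reverse reconciliation does not help. The six-state condition is therefore necessary.

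For BB84, Eve is free to choose $t_y=t_xt_z$, which corresponds to independent bit and phase flips. Then $m_6=t_x^2$, and for both key bases (\ref{six}) reduces to (\ref{main}). Hence (\ref{main}) is necessary as well. For equal error rates this is the bound of \cite{fuchs}.

\section{Continuous-variable protocols}
\label{seccv}

\subsection{Status of security proofs}

We consider Gaussian-modulated coherent states with homodyne detection and reverse reconciliation. We follow the notation of Ref.~\cite{review}, Sec.~V.B. In shot-noise units, the covariance matrices of the $x$ and $p$ quadratures of $\rho_{AB}$ are
\begin{equation}
\begin{pmatrix}
v&\pm\sqrt{t\eta(v^2-1)}\\
\pm\sqrt{t\eta(v^2-1)}&t\eta(v+\delta)
\end{pmatrix}.
\label{cov}
\end{equation}
Here $v-1$ is the modulation variance, $t\eta$ is the transmittance, and $\delta$ is the total noise referred to the input. The first moments vanish, and the observed data are taken to be Gaussian. Eve may choose any state, Gaussian or not, that is compatible with these statistics.

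Against \textit{individual} attacks, a key can be extracted if \cite{grosshans,review}
\begin{equation}
(t\eta)^2\,(\delta+1)\,(\delta+1/v)<1.
\label{cv}
\end{equation}
The bound of \cite{review} for collective attacks replaces Eve's Shannon information by the Holevo quantity, and is more restrictive. We show that (\ref{cv}) is the exact condition for collective attacks too.

\subsection{Collective attacks}

Bob is now the sender, and the quantity to be estimated is his outcome $x_B$. The case of $p_B$ is identical. From her heterodyne outcome, Alice obtains a linear estimate with error $t\eta(\delta+1)$.

For Eve we use the argument of \cite{grosshans}. For any observable $T$ on $E$ and any real $\alpha$, the uncertainty relation gives
\begin{equation}
\moy{(x_B-T)^2}\,\moy{(p_B-\alpha p_A)^2}\geq1.
\end{equation}
By (\ref{cov}), the minimum of the second factor is $t\eta(\delta+1/v)$. Thus every compatible attack has
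\begin{equation}
m_E\geq\frac1{t\eta(\delta+1/v)}.
\label{mecv}
\end{equation}
This exceeds Alice's error exactly when (\ref{cv}) holds.

To obtain finite alphabets, round $x_B$ and Alice's estimate to finitely many values. By the triangle inequality, the root-mean-square errors change by at most the root-mean-square rounding errors. These can be made arbitrarily small, and they depend only on the observed distribution. The strict inequality survives uniformly over the attacks, and Theorem 1 gives $r>0$.

Conversely, the entangling cloner followed by homodyne detection gives Eve a variable that is jointly Gaussian with $x_B$ and saturates (\ref{mecv}) \cite{cloner,review}. If (\ref{cv}) fails, this variable is at least as correlated with $x_B$ as Alice's. By rescaling it and adding noise, Eve obtains data that have the same joint distribution with Bob's data as Alice's have. She can then compute the key from Bob's messages as reliably as Alice, so $r=0$.

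Without electronic noise one has $\delta=(1-t\eta)/(t\eta)+\epsilon$, where $\epsilon$ is the excess noise. Condition (\ref{cv}) becomes
\begin{equation}
2\epsilon-1+\frac1v+t\eta\,\epsilon\left(\epsilon-1+\frac1v\right)<0.
\end{equation}
It holds \textit{at every distance} if $\epsilon<\frac12(1-1/v)$. The limit $\epsilon<\frac12$, derived in \cite{review} for individual attacks, is therefore valid for collective attacks.

\section{Comparison of the thresholds}
\label{seccomp}

\begin{table}[t]
\begin{tabular}{|l|c|c|}\hline
One-way procedure & BB84 & Six-state\\\hline
No pre-processing \cite{sp,lo} & $11.0\%$ & $12.6\%$\\
Bitwise noise \cite{kgr} & $12.4\%$ & $14.1\%$\\
Noise and block codes \cite{srs,kern} & $12.9\%$ & $14.59\%$\\\hline
This paper (optimal) & $14.64\%$ & $16.24\%$\\\hline
\end{tabular}
\caption{Error rates below which a key can be extracted against general attacks, for single-photon signals.}
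\label{tab}
\end{table}

Table \ref{tab} collects the results for qubits. For both protocols, the lower bound now meets the upper bound.\footnote{The numerical upper bound quoted in \cite{kgr} for the six-state protocol is $0.1623$. The exact threshold is $0.16243\ldots$, so the last digit of that figure has to be corrected.}

In all three cases that we have solved exactly, the attack that makes the key vanish is an individual one. Eve stores each system until the bases are announced and then measures it separately. Collective measurements may reduce the secret fraction, but they do not move the point at which it reaches zero.

\section{Perspectives}
\label{secpersp}

\subsection{Open issues within QKD}

Our results concern thresholds only. Lemma 2 is an existence statement and gives no bound on the block length $n$. The guaranteed fraction (\ref{r0}) is exponentially small in $n$. We therefore claim no gain at the error rates where devices usually operate. The optimal secret fraction below the threshold remains unknown, as do explicit codes of moderate length.

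For continuous variables we have treated collective attacks only. The reduction (S2) does not apply to them as it stands.

\subsection{Beyond QKD}

Hirche \cite{hirche} proved that a quantum channel has zero private capacity under the following condition: for every uniform bit coded into any number of channel uses, the environment's mean-square error is at most the receiver's. Theorem 1 shows that this condition is also necessary. If some coding violates it, let $A$ be the bit and $B$ the outcome of the receiver's best measurement. The input distributions $R_\pm$ then give $I(U:B^n)>I(U:E^n)$, so the private capacity is positive.

\appendix

\section{Purifications of the biased blocks}
\label{apppur}

In this Appendix we prove Lemma 1. The purifications are given by Uhlmann's parallel transport \cite{uhlmann}. The Gaussian limit is an elementary form of local asymptotic normality \cite{guta}. What we need in addition is an error term that does not depend on the attack.

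Let $\rho=\sum_aP(a)\rho_a$ and $D=\sum_aP(a)d(a)\rho_a$, and restrict $E$ to the support of $\rho$. Eve's state for one biased symbol is $\rho(\theta)=\rho+\theta D$. We have $\Tr D=0$ and $-\rho\leq D\leq\rho$. Hence $\rho(\theta)\geq\rho/2>0$ for $|\theta|\leq\frac12$.

Let $L_\theta$ be the unique Hermitian solution of
\begin{equation}
\rho(\theta)L_\theta+L_\theta\,\rho(\theta)=2D.
\label{sld}
\end{equation}
It depends smoothly on $\theta$. Taking the expectation of (\ref{sld}) in an eigenvector of $L_\theta$ shows that $\|L_\theta\|\leq2$ and $\|L_0\|\leq1$. The sum in (\ref{me}) equals
\begin{equation}
\Ex\,d^2-\Tr(\rho L_0^2)+\Tr\left[\rho(T-L_0)^2\right],
\end{equation}
so $F_E=\Tr(\rho L_0^2)$.

Start from a purification $\varphi_0$ of $\rho$, and solve
\begin{equation}
\dot\varphi_\theta=\tfrac12L_\theta\,\varphi_\theta.
\end{equation}
The reduced state $\varrho$ of $\varphi_\theta$ obeys the linear equation $\dot\varrho=\frac12(L_\theta\varrho+\varrho L_\theta)$. By (\ref{sld}), so does $\rho(\theta)$, with the same initial value. Therefore $\varphi_\theta$ purifies $\rho(\theta)$. Moreover,
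\begin{equation}
\|\dot\varphi_\theta\|\leq1,\quad
\|\dot\varphi_0\|^2=\frac{F_E}4\leq\frac14,\quad
\braket{\varphi_\theta}{\dot\varphi_\theta}=0.
\label{props}
\end{equation}
The last equality holds because $\Tr[\rho(\theta)L_\theta]=\Tr D$.

We now bound the variation of $\dot\varphi_\theta$. The difference $\Delta=L_\theta-L_0$ satisfies
\begin{equation}
\rho(\theta)\Delta+\Delta\rho(\theta)=-\theta\,(DL_0+L_0D).
\end{equation}
Multiplying by $\Delta$ and taking the trace gives
\begin{equation}
\|\Delta\varphi_\theta\|^2=-\theta\,\mathrm{Re}\,\Tr(DL_0\Delta).
\end{equation}
By the Cauchy--Schwarz inequality, with $|d|\leq1$ and $\|L_0\|\leq1$,
\begin{align}
|\Tr(DL_0\Delta)|&\leq\sum_aP(a)\sqrt{\Tr(\rho_a\Delta^2)}\nonumber\\
&\leq\sqrt{\Tr(\rho\Delta^2)}\leq\sqrt2\,\|\Delta\varphi_\theta\|.
\end{align}
Thus $\|\Delta\varphi_\theta\|\leq\sqrt2|\theta|$. Since $\|\varphi_\theta-\varphi_0\|\leq|\theta|$, we obtain
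\begin{equation}
\|\dot\varphi_\theta-\dot\varphi_0\|\leq\tfrac12\|\Delta\varphi_\theta\|+\tfrac12\|\varphi_\theta-\varphi_0\|\leq2|\theta|.
\label{lip}
\end{equation}

The last relation in (\ref{props}) gives $\braket{\varphi_\theta}{\dot\varphi_y}=\braket{\varphi_\theta-\varphi_y}{\dot\varphi_y}$. Integrating over $y$,
\begin{equation}
\braket{\varphi_\theta}{\varphi_{\theta'}}=1-\int_\theta^{\theta'}\!dy\int_\theta^y\!dx\,\braket{\dot\varphi_x}{\dot\varphi_y}.
\end{equation}
Let $\tau=\max(|\theta|,|\theta'|)$. By (\ref{props}) and (\ref{lip}), the integrand differs from $F_E/4$ by at most $3\tau$. Therefore
\begin{equation}
\left|\braket{\varphi_\theta}{\varphi_{\theta'}}-1+\frac{F_E}8(\theta-\theta')^2\right|\leq6\tau^3.
\end{equation}

To replace $F_E$ by $f$, append to the purifying system a qubit in the state $\cos(w\theta)\ket0+\sin(w\theta)\ket1$, with $w^2=(f-F_E)/4\leq\frac14$. The scalar product becomes
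\begin{equation}
1-\frac f8(\theta-\theta')^2+O(\tau^3),
\end{equation}
with an absolute constant in the error term. Let $\Psi_\xi$ be the $n$-th tensor power of the resulting vector, with $\theta$ given by (\ref{theta}). Then
\begin{equation}
\braket{\Psi_\xi}{\Psi_{\xi'}}=\left[1-\frac{(\xi-\xi')^2}{2n}+O(n^{-3/2})\right]^n,
\end{equation}
which implies (\ref{gram}).

\section{Superpositions of Gaussian wave packets}
\label{appgauss}

In this Appendix we prove Lemma 2. By duality, it reduces to a uniqueness statement of the same kind as Hardy's uncertainty principle \cite{hardy}. We use two classical theorems (\cite{koosis}, Chap.~III). Both concern functions that are holomorphic in a domain and continuous on its closure.

\begin{itemize}
\item[(i)] \textit{Phragm\'en--Lindel\"of.} If $|k(\zeta)|\leq c\,e^{|\zeta|}$ in a quadrant and $k$ is bounded on its two sides, then $k$ is bounded in the quadrant.
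\item[(ii)] \textit{Logarithmic integral.} If $k$ is bounded in the upper half-plane and is not identically zero, then $\int_{\mathbb R}\ln|k(x)|\,(1+x^2)^{-1}dx>-\infty$.
\end{itemize}

We work in the real space $L^2(\mathbb R)$. Let $\cal S$ be the set of finite sums $\sum_jc_j\psi_{\xi_j}$ with $\xi_j\geq0$ and $\sum_j|c_j|e^{-\gamma\xi_j^2}\leq s$. It is convex and symmetric. It suffices to show that it is dense.

Suppose that it is not. By the Hahn--Banach theorem, there is a function $\chi\neq0$ such that $|\braket\chi v|$ is bounded for $v\in\cal S$. Since $s\,e^{\gamma\xi^2}\psi_\xi\in\cal S$, we have
\begin{equation}
|\braket{\chi}{\psi_\xi}|\leq c\,e^{-\gamma\xi^2}\qquad(\xi\geq0).
\end{equation}
Here and below, $c$ denotes a constant that may change from line to line. Define the entire function
\begin{equation}
G(w)=\int\chi(q)\,e^{-q^2+2qw}\,dq.
\end{equation}
The Cauchy--Schwarz inequality gives $|G(w)|\leq c\,e^{(\mathrm{Re}\,w)^2}$. For real $\xi$, $G(\xi)$ is proportional to $e^{\xi^2}\braket\chi{\psi_\xi}$. Hence $|G(\xi)|\leq c\,e^{-(\gamma-1)\xi^2}$ for $\xi\geq0$.

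On the closed upper half-plane, set
\begin{equation}
k(\zeta)=e^{i\zeta}\,G(\sqrt\zeta),
\end{equation}
with $\sqrt\zeta$ in the first quadrant. Then $|k(\zeta)|\leq c\,e^{|\zeta|}$ everywhere. For $x\geq0$ we have
\begin{gather}
|k(-x)|\leq c,\qquad|k(ix)|\leq c\,e^{-x/2},\nonumber\\
|k(x)|\leq c\,e^{-(\gamma-1)x}.
\label{decay}
\end{gather}
Applying (i) to both quadrants shows that $k$ is bounded. Because $\gamma>1$, the last estimate in (\ref{decay}) makes the integral in (ii) equal to $-\infty$. So $k$ vanishes identically, and so does $G$.

On the imaginary axis, $G$ is the Fourier transform of the integrable function $\chi(q)e^{-q^2}$. Therefore $\chi=0$, which is a contradiction.

\section{The exact condition for a binary receiver}
\label{appbin}

In this Appendix we prove Theorem 2. We write $\mu_a=\Ex[B|A=a]$ and use natural logarithms.

\subsection{If the observable exists}

Let $Z$ be the outcome of measuring $T$. Every function of $B$ has the form $\alpha+\beta B$. By (\ref{mimic}), for each $a$ the variable $\alpha+\beta Z$ has the same conditional mean and no larger conditional second moment.

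Let $p$ be a strictly positive distribution of $A$, and let $\sum_aw_a=0$. Along the line $p+yw$, at $y=0$,
\begin{align}
-\frac{d^2H(B)}{dy^2}&=\sum_b\frac{[\sum_aw_aP(b|a)]^2}{\sum_ap_aP(b|a)}\nonumber\\
&=\max_g\sum_a\left\{2w_a\Ex[g|a]-p_a\Ex[g^2|a]\right\},
\end{align}
where $g$ runs over the functions of $B$. The same formula holds for $Z$, and by the previous remark its maximum is at least as large. Hence $H(Z)-H(B)$ is a concave function of the distribution of $A$. This is van Dijk's condition for $Z$ to be less noisy than $B$ \cite{vandijk}. Jensen's inequality gives $I(U:B|V)\leq I(U:Z|V)$ for every Markov chain in (S3), and (\ref{ac}) vanishes.

Suppose that each signal also carries a public label, such as the pair of bases, and that a suitable $T$ exists for each value of the label. The same inequality then holds conditioned on the label. By the chain rule, the conclusion is unchanged.

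\subsection{If the observable does not exist}

Let $\cal K$ be the set of pairs of real vectors $(\alpha,\beta)$ such that, for some observable $T$,
\begin{equation}
\alpha_a=\Tr(\rho_aT),\qquad\beta_a\geq\Tr(\rho_aT^2)
\end{equation}
for all $a$. This set is convex. It is also closed, because $T$ can be compressed to the support of $\sum_a\rho_a$, where a bound on $\beta$ gives a bound on $T$.

By assumption, the point $\alpha_a=\mu_a$, $\beta_a=1$ lies outside $\cal K$. It can be strictly separated from it, so there are numbers $p_a$ and $w_a$ with
\begin{equation}
\inf_{\cal K}\sum_a(p_a\beta_a-2w_a\alpha_a)>\sum_a(p_a-2w_a\mu_a).
\label{sep}
\end{equation}
Each $\beta_a$ can be increased at will, so $p_a\geq0$. Since $\beta_a\geq0$ on $\cal K$, a small increase of all the $p_a$ preserves (\ref{sep}). After rescaling, we may thus assume that $p$ is a strictly positive probability distribution.

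Alice keeps each symbol with probability proportional to $p_a/P(a)$, and announces which ones she has kept. These symbols have distribution $p$. Take $d(a)=w_a/p_a$, and add $\sum_ap_ad(a)^2$ to both sides of (\ref{sep}). For the kept symbols, the result is
\begin{equation}
m_E>\Ex\left[(d(A)-B)^2\right]\geq m_B.
\end{equation}
Theorem 1 and (S1) then give $r>0$.

\end{document}
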